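\documentclass{amsart}

\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\rrn}{\mathbb{R}^{n+1}}
\newcommand{\la}{\lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\sg}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\escpr}[1]{\langle #1\rangle}
\newcommand{\hs}{\nabla^2V}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\ind}{\mathcal{Q}}
\newcommand{\gi}{\mathcal{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
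\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetric sets for log-concave measures with a soft direction]{Regularity and uniqueness of isoperimetric sets for log-concave measures with a soft direction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider $\rrn$, or a convex cylinder in $\rrn$, with a uniformly log-concave density $e^{-V}$. Suppose that $V$ is much less convex along one direction than along the orthogonal ones. We prove that every isoperimetric region, of any volume, is bounded by a smooth entire Lipschitz graph. In particular there are no singularities in any dimension. No symmetry or product structure is assumed, and the constants depend neither on the dimension nor on the volume. The theorem applies to any log-concave measure of bounded condition number after stretching it by a factor that depends only on that number; in this case we also show that the least-area bisecting hypersurface is unique. For these measures, this proves the Lipschitz graph property conjectured by Jerison. The main tool is a dimension-free flatness criterion for stable sets, obtained by testing stability with the distance from the Gauss map to a convex cone. Finally, we find arbitrarily small perturbations of the planar Gaussian measure for which no isoperimetric region is bounded by a graph.
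\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Half-spaces solve the isoperimetric problem in Gauss space, by the theorem of Sudakov and Tsirel'son \cite{st} and Borell \cite{borell}. Bakry and Ledoux \cite{bl} proved that the Gaussian profile remains a lower bound for any \emph{log-concave perturbation} of a Gaussian measure, that is, for any probability density $e^{-V}$ with $\hs\geq a\,\Id$, $a>0$. Their inequality does not describe the shape of the minimizers.

The shape is known when the perturbation preserves a Gaussian factor. Rosales \cite{rosales} treated half-spaces and slabs with a concave perturbation depending on the distance to the boundary. He classified the stable sets, allowing for singularities, and deduced that the minimizers are the half-spaces perpendicular to the boundary. Related results for product densities are due to Brock, Chiacchio and Mercaldo \cite{bcm} and to Rosales \cite{rosales2}, and the smooth stable hypersurfaces of Gauss space were found by McGonagle and Ross \cite{mr}. In all these cases the minimizers are smooth because they turn out to be flat.

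\subsection{The shape of minimizers for log-concave densities}

For a general log-concave density no explicit solution can be expected, and the question is which features of half-spaces survive. Geometric Measure Theory gives smoothness of an isoperimetric boundary in $\rrn$ outside a set of dimension at most $n-7$, see \cite{morgan}. No local argument can do better, in view of the Simons cone \cite{bdg}. Sternberg and Zumbrun \cite{sz2,sz} showed that stability in a convex domain forces connectedness and, in a ball, rules out the Simons cone. This raised the question of whether convexity removes the singularities altogether.

Jerison \cite[Conjs.~2.3 and 2.4]{jerison} proposed a stronger statement: \emph{isoperimetric boundaries are Lipschitz graphs}. He conjectured this for convex bodies, and for strictly log-concave densities of suitable growth with a Lipschitz constant depending on the dimension and the volume. Some restriction on the density is needed, since the numerical examples of Kolesnikov and Zhdanov \cite{kz} include bounded minimizers. The positive results known to us use symmetry, a product structure, or the compactness of a fixed cross-section, as in the work on cylinders by Ritor\'e and Vernadakis \cite{rv} and by Castro \cite{castro}.

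\subsection{The setting and the main results}

Let $\Om=\rr\times K$, where $K\subseteq\rr^n$ is a smooth convex open set, possibly $\rr^n$. We write $p=(t,y)$ and $e=\ptl_t$. Let $f=e^{-V}$ be a probability density with $V\in C^\infty(\overline{\Om})$. We say that $e$ is a \emph{soft direction with constants} $(a,b,d)$, all positive, if
\begin{equation}
\label{eq:soft}
\hs\geq a\,\Id,\qquad \hs(e,e)\leq b,\qquad \hs(\xi,\xi)\geq d\,|\xi|^2\quad\text{for }\xi\perp e
\end{equation}
at every point. We put $\ka:=b/a\geq 1$. No further bound is imposed on the mixed or transversal derivatives of $V$. Our main result is Theorem~\ref{th:main}:

\begin{quotation}
\emph{There is $C(\ka)$, depending only on $\ka$, such that if $d\geq C(\ka)\,b$, then every isoperimetric region in $\Om$, of any volume, has the form $\{t<u(y)\}$ or $\{t>u(y)\}$, where $u\in C^\infty(\overline K)$ and $|\nabla u|\leq 100\,\ka\sqrt{b/d}$.}
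\end{quotation}

Thus singularities are absent in all dimensions, and the graph property holds with a constant independent of both the dimension and the volume. To our knowledge this is the first result of its kind for a set of densities on $\rrn$ which is open under uniformly small changes of $\hs$. The order $\sqrt{b/d}$ of the slope is optimal.

The hypothesis can be achieved by a linear change of variables. If $a_0\,\Id\leq\nabla^2V_0\leq\ka a_0\,\Id$, then the theorem applies to $V_0(t/L,y)$ as soon as $L\geq L(\ka)$. For these elongated measures we also prove uniqueness (Theorem~\ref{th:unique} and Corollary~\ref{cor:stretch}):

\begin{quotation}
\emph{After stretching a log-concave measure of condition number $\ka$ in any direction by a sufficiently large factor depending only on $\ka$, all its isoperimetric boundaries are smooth graphs, and exactly one of them bisects the measure.}
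\end{quotation}

\subsection{Perturbations of Gaussian measures}

Near a Gaussian measure the gap between $b$ and $d$ need not be large. Let $V=(t^2+d|y|^2)/2+W$ with $d>1$ and $W$ convex. Theorem~\ref{th:gauss} shows that all minimizers are bounded by smooth graphs provided
\[
|\nabla\ptl_tW|\leq\tfrac{1}{1500}\,(1-1/d).
\]
The results of \cite{rosales} concern perturbations independent of $t$. Here $W$ may depend on all the variables, and its dependence on $y$ may be arbitrarily strong.

The order of this bound is optimal as $d\to1$. In Proposition~\ref{prop:spiral} we construct smooth even potentials on $\rr^2$, with Hessian arbitrarily close to the identity, for which every unbounded end of a stationary curve is an infinite spiral. So the graph property can fail at every volume even for uniformly convex potentials of quadratic growth.

We do not decide the regularity question for densities without a soft direction, nor for general convex bodies. The constant $C(\ka)$ comes from a compactness argument on the real line and is not explicit.

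\subsection{The method}

The components of the unit normal $N$ are classical test functions for stability. In the Gaussian setting they were used in \cite{rosales,mr} and by Barchiesi, Brancolini and Julin \cite{bbj}. For general $V$ they solve a linear system coupled by $\hs$. We use instead the \emph{distance from $N$ to a circular cone} around $e$. Under \eqref{eq:soft} this function is a subsolution of the Jacobi operator, and stability then forces its support to be either empty or large. The outcome is Theorem~\ref{th:flat}: a stable set whose \emph{mean} normal is close to $e$ is bounded by a smooth Lipschitz graph. The threshold is explicit and independent of the dimension. No local $\eps$-regularity theorem enters its proof.

Invariant convex sets for elliptic systems go back to Weinberger \cite{weinberger}. An invariant cone also underlies the monotonicity theorem of Atar and Burdzy \cite{ab} for Neumann eigenfunctions. The singular set is handled through the null capacity property proved in \cite{rosales}.

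It remains to show that the mean normal of a minimizer is close to $\pm e$, uniformly in the volume. We reduce this to a one-dimensional problem by slicing. For small volumes the two tails of the measure may be almost equally efficient, and we use stability a second time to show that only one of them is occupied.

\subsection{Organization}

Section~\ref{sec:prelim} collects the known results that we need. Section~\ref{sec:stable} contains the flatness criterion for stable sets, and Section~\ref{sec:normal} the estimate of the mean normal. The main theorems and the spiral example are in Section~\ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $\Om=\rr\times K$ and $f=e^{-V}$ are as above, $\mu:=f\,dp$, and $P(E)$ is the weighted perimeter of $E$ relative to $\Om$. An \emph{isoperimetric region} minimizes $P$ among sets with a given volume $\mu(E)\in(0,1)$. Sets are identified up to null sets.

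\subsection{Uniformly log-concave measures}

Let $\gi=\Phi'\circ\Phi^{-1}$ be the Gaussian isoperimetric profile, where $\Phi$ is the standard normal distribution function. It is concave, symmetric about $1/2$, and
\begin{equation}
\label{eq:gi}
\gi(x)\geq c_0\,x\sqrt{\log(1/x)},\qquad 0<x\leq 1/2,
\end{equation}
for a universal $c_0>0$. Let $m=e^{-W}dx$ be a probability measure on a convex open set, with $\nabla^2W\geq c\,\Id$ and $c>0$. Its weighted perimeter satisfies
\begin{equation}
\label{eq:bl}
P_m(B)\geq\sqrt c\ \gi(m(B)).
\end{equation}
Moreover,
\begin{equation}
\label{eq:lsi}
\Var_m g\leq\frac1c\int|\nabla g|^2dm,\qquad \Ent_m(g^2)\leq\frac2c\int|\nabla g|^2dm,
\end{equation}
and a $\theta$-Lipschitz function $g$ of mean zero satisfies $\int e^{rg}dm\leq e^{r^2\theta^2/(2c)}$ for $r\in\rr$. See \cite{bl,be}. These facts also follow from the Gaussian case by Caffarelli's contraction theorem \cite{caffarelli}.

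\subsection{Isoperimetric and stable sets}
\label{subsec:stable}

Assume that $\hs\geq a\,\Id$. We use the word \emph{stable} for an open set $E\subset\Om$ of finite perimeter, with $0<\mu(E)<1$, having the following properties.

\begin{itemize}
\item[(S1)] $\overline{\ptl E\cap\Om}=\Sg\cup\Sg_0$, where $\Sg_0$ is closed and has zero area, and $\Sg$ is a smooth hypersurface with $\ptl\Sg=\Sg\cap\ptl\Om$.
\item[(S2)] $\Sg$ has null weighted capacity. In particular, there are $\var_k\in C_0^\infty(\Sg)$ with $0\leq\var_k\leq1$, $\var_k\to1$ pointwise, and $\int_\Sg|\nabla_\Sg\var_k|^2f\to0$.
\item[(S3)] $E$ is a second order minimum of $P$ under compactly supported variations that preserve $\Om$ and the volume.
\end{itemize}

Isoperimetric regions exist for every volume and are stable in this sense, see \cite[Thms.~3.1, 3.2 and 3.6]{rosales}.

Let $N$ be the outer unit normal along $\Sg$, $A=DN$ the shape operator, and $\II\geq0$ the second fundamental form of $\ptl\Om$. For a stable set, $\divv_\Sg N-\escpr{\nabla V,N}$ is constant and $\Sg$ meets $\ptl\Om$ orthogonally. We denote by $\sg$ and $\sg_\ptl$ the weighted Hausdorff measures on $\Sg$ and $\ptl\Sg$, both \emph{divided by} $P(E)$. Thus $\sg$ is a probability measure, and a bar denotes the mean with respect to it. We write
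\[
h:=\escpr{N,e},\qquad s:=\sqrt{1-h^2},\qquad \rho:=\hs(N,N)\geq a.
\]
The index form is
\[
\ind(u_1,u_2):=\int_\Sg\big\{\escpr{\nabla_\Sg u_1,\nabla_\Sg u_2}-(|A|^2+\rho)\,u_1u_2\big\}\,d\sg-\int_{\ptl\Sg}\II(N,N)\,u_1u_2\,d\sg_\ptl .
\]
For vector-valued functions we add the contributions of the components. We call a function \emph{admissible} if it is bounded, locally Lipschitz, and has gradient in $L^2(\sg)$.

\begin{proposition}[{\cite[Prop.~4.2]{rosales}}]
\label{prop:stab}
If $E$ is stable, then $|A|^2+\rho\in L^1(\sg)$ and $\II(N,N)\in L^1(\sg_\ptl)$. Moreover, $\ind(u,u)\geq0$ for every admissible $u$ with $\bar u=0$.
\end{proposition}

In particular, Lipschitz functions of $N$ are admissible. Also, any bounded Lipschitz function $\var$ of the coordinate $t$ satisfies
\begin{equation}
\label{eq:poincare}
a\,\Var_\sg\var\leq\|\var'\|_\infty^2 .
\end{equation}

\section{Stable sets and invariant cones}
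\label{sec:stable}

In this section we assume the first two inequalities in \eqref{eq:soft}, and $E$ is a stable set. By the Cauchy--Schwarz inequality for $\hs$,
\begin{equation}
\label{eq:cs}
|\hs(N,e)|\leq\sqrt{b\rho}.
\end{equation}

\subsection{Stability inequalities}

\begin{lemma}
\label{lem:jacobi}
Let $Y$ be an admissible vector field of the form $Y=\alpha e+\beta N$, with $\alpha,\beta$ bounded. Then
\[
\ind(N,Y)=-\int_\Sg\hs(N,Y)\,d\sg-\int_{\ptl\Sg}\beta\,\II(N,N)\,d\sg_\ptl .
\]
In particular, $\ind(h,u)=-\int_\Sg u\,\hs(N,e)\,d\sg$ for every admissible function $u$.
\end{lemma}

\begin{proof}
Let $\Delta_f=\Delta_\Sg-\escpr{\nabla V,\nabla_\Sg\,\cdot\,}$. The Codazzi equation gives $\Delta_\Sg N=\nabla_\Sg(\divv_\Sg N)-|A|^2N$. Differentiating the stationarity condition, we find
\[
\nabla_\Sg(\divv_\Sg N)=(\hs\,N)^\top+A(\nabla V)^\top,
\]
where $\top$ denotes the part tangent to $\Sg$. Hence
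\begin{equation}
\label{eq:system}
\Delta_fN+(|A|^2+\rho)\,N=\hs\,N .
\end{equation}

Along $\ptl\Sg$, the inner conormal $\nu$ is the inner normal of $\ptl\Om$. If $T$ is tangent to $\ptl\Sg$, then $\escpr{D_\nu N,T}=\escpr{D_TN,\nu}=\II(N,T)$. Both $e$ and $N$ are tangent to $\ptl\Om$, and $\II(\cdot,e)=0$. Therefore
\[
\escpr{D_\nu N,Y}+\II(N,N)\escpr{N,Y}=\II(N,Y)=\beta\,\II(N,N).
\]
Integration by parts now proves the formula for $\var_kY$, with $\var_k$ as in (S2). The term containing $\nabla_\Sg\var_k$ tends to zero because $|A|\in L^2(\sg)$. The other terms converge by dominated convergence, using Proposition~\ref{prop:stab} and \eqref{eq:cs}. The last assertion is the case $Y=ue$.
\end{proof}

Next we restore the volume by a translation along $e$.

\begin{lemma}
\label{lem:restore}
Suppose that $\bar h\geq3/4$. Then $\bar\rho\leq20\,b$, and every admissible function $u\geq0$ satisfies
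\begin{equation}
\label{eq:restore}
-\ind(u,u)\leq\frac83\,\sqrt b\ \bar u\int_\Sg u\sqrt\rho\,d\sg+8\,b\,\bar u^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be admissible, scalar or vector-valued, and put $\tau:=\bar u/\bar h$. Then $u-\tau h$ has mean zero. Proposition~\ref{prop:stab}, Lemma~\ref{lem:jacobi} and \eqref{eq:cs} give
\[
-\ind(u,u)\leq\sqrt b\,\Big(2|\tau|\int_\Sg|u|\sqrt\rho\,d\sg+|\tau|^2\sqrt{\bar\rho}\Big).
\]
Take $u=N$. Since $-\ind(N,N)\geq\bar\rho$ and $|\tau|\leq4/3$, we get $\bar\rho\leq\frac{40}{9}\sqrt{b\bar\rho}$, so $\bar\rho\leq20\,b$. Inserting this bound, and noting that $\frac{16}{9}\sqrt{20}<8$, we obtain \eqref{eq:restore}.
\end{proof}

\subsection{The distance to a cone}

For $0<\theta\leq1$ let
\[
\cone_\theta:=\{\xi_0e+\xi'\,;\ \xi'\perp e,\ |\xi'|\leq\theta\xi_0\}.
\]
Let $\cone_\theta^\circ=\{\theta|\xi'|\leq-\xi_0\}$ be its polar cone. We say that $\theta$ is \emph{adapted} to $V$ if one of the following conditions holds at all points, for all unit vectors $\omega\perp e$:
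\begin{itemize}
\item[(i)] $\theta=1$ and $\hs(\omega,\omega)\geq\hs(e,e)$;
\item[(ii)] $\theta^2\,\hs(\omega,\omega)\geq4\,\hs(e,e)$.
\end{itemize}

\begin{lemma}
\label{lem:algebra}
Let $\theta$ be adapted, and let $Y$ be the nearest point to $N$ in $\cone_\theta^\circ$. Then $Y=\alpha e+\beta N$ with $|\alpha|\leq2$ and $0\leq\beta\leq1$, and
\[
\hs(N,Y)\geq\frac{1}{10\ka}\,|Y|^2\rho .
\]
\end{lemma}

\begin{proof}
If $N\in\cone_\theta$ then $Y=0$, and if $N\in\cone_\theta^\circ$ then $Y=N$. In both cases the claim is clear. Otherwise write $N=he+s\omega$ with $\omega\perp e$ a unit vector, and consider the orthonormal vectors
\[
x:=\frac{e+\theta\omega}{\sqrt{1+\theta^2}}\in\ptl\cone_\theta,\qquad z:=\frac{\omega-\theta e}{\sqrt{1+\theta^2}}\in\ptl\cone_\theta^\circ .
\]
Then $N=\chi x+\psi z$ with $\chi,\psi>0$, and $Y=\psi z$. Both $Y$ and $N-Y$ have positive $\omega$-component, which gives the stated form of $Y$.

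Put $B=\hs(e,e)$, $D=\hs(\omega,\omega)$ and $M=\hs(e,\omega)$, so that $M^2\leq BD$. We have
\[
(1+\theta^2)\,\hs(x,z)=\theta(D-B)+(1-\theta^2)M .
\]
This is nonnegative in case (i). In case (ii) it is at least $\frac34\theta D-\frac12\theta D\geq0$. Hence
\[
\hs(N,Y)=\psi^2\,\hs(z,z)+\psi\chi\,\hs(x,z)\geq\psi^2\,\hs(z,z).
\]
Since $\rho\leq\hs(x,x)+\hs(z,z)$, it suffices to prove that $\hs(x,x)\leq9\ka\,\hs(z,z)$. If $\theta^2D\geq4B$, then
\[
\frac{\hs(x,x)}{\hs(z,z)}\leq\bigg(\frac{\sqrt B+\theta\sqrt D}{\sqrt D-\theta\sqrt B}\bigg)^2\leq9 .
\]
In the remaining case $\theta=1$ and $D<4B$, so that $\hs(x,x)\leq9b/2$, while $\hs(z,z)\geq a$.
\end{proof}

\begin{proposition}[A dichotomy for the Gauss map]
\label{prop:dichotomy}
Let $\theta$ be adapted and suppose that $\bar h\geq3/4$. Then either $N\in\cone_\theta$ at every point of $\Sg$, or
\[
\sg(\{N\notin\cone_\theta\})\geq\frac{1}{110\,\ka^2}.
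\]
\end{proposition}

\begin{proof}
Let $Y$ be as in Lemma~\ref{lem:algebra}, and put $\psi:=|Y|=\mathrm{dist}(N,\cone_\theta)$. Both $Y$ and $\psi$ are admissible, and $\escpr{N,Y}=\psi^2$. The projection $\Pi$ onto a closed convex set satisfies $|\Pi\xi-\Pi\xi'|^2\leq\escpr{\xi-\xi',\Pi\xi-\Pi\xi'}$. Hence, almost everywhere on $\Sg$,
\[
|\nabla_\Sg\psi|^2\leq|\nabla_\Sg Y|^2\leq\escpr{\nabla_\Sg N,\nabla_\Sg Y}.
\]
Let $R:=\int_\Sg\psi^2\rho\,d\sg$. Lemmas~\ref{lem:jacobi} and \ref{lem:algebra} yield
\[
\ind(\psi,\psi)\leq\ind(N,Y)\leq-\frac{R}{10\ka}.
\]

Let $m:=\sg(\{\psi>0\})$. By the Cauchy--Schwarz inequality, $\bar\psi\leq\sqrt{mR/a}$ and $\int_\Sg\psi\sqrt\rho\,d\sg\leq\sqrt{mR}$. Thus \eqref{eq:restore} gives
\[
\frac{R}{10\ka}\leq\Big(\frac83\sqrt\ka+8\ka\Big)\,mR\leq11\,\ka\,mR .
\]
So either $R=0$, which means that $\psi\equiv0$, or $m\geq1/(110\ka^2)$.
\end{proof}

\begin{theorem}[Flat stable sets are graphs]
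\label{th:flat}
Suppose that $\hs\geq a\,\Id$, and that $\hs(e,e)\leq\min\{b,\hs(\omega,\omega)\}$ at all points for all unit vectors $\omega\perp e$. Let $E$ be a stable set with
\[
|\bar h|\geq1-\frac{1}{400\,\ka^2}.
\]
Then $E=\{t<u(y)\}$ or $E=\{t>u(y)\}$, where $u\in C^\infty(\overline K)$ and $|\nabla u|\leq1$. If \eqref{eq:soft} holds, then also $|\nabla u|\leq100\,\ka\sqrt{b/d}$.
\end{theorem}

\begin{proof}
Passing to the complement, we may assume that $\bar h>0$. Where $N\notin\cone_1$ we have $h<1/\sqrt2$. Hence
\[
\sg(\{N\notin\cone_1\})\leq\frac{1-\bar h}{1-1/\sqrt2}<\frac{1}{110\,\ka^2},
\]
and Proposition~\ref{prop:dichotomy} shows that $N\in\cone_1$ on $\Sg$.

As $\Sg_0$ has zero area, the distributional derivative of $\mathbf 1_E$ in any direction $\xi\in\cone_1$ is a nonpositive measure on the convex set $\Om$. It follows that $E=\{t<u(y)\}$ for some $u:K\to[-\infty,+\infty]$ with $u(y')\geq u(y)-|y'-y|$. Since $0<\mu(E)<1$, the function $u$ is finite and $1$-Lipschitz.

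The stationarity of $\Sg$ says that, for some constant $\la$,
\[
\int_K\bigg\{\frac{\escpr{\nabla u,\nabla\eta}}{\sqrt{1+|\nabla u|^2}}-\Big(\ptl_tV\sqrt{1+|\nabla u|^2}+\la\Big)\eta\bigg\}\,e^{-V(u(y),y)}\,dy=0
\]
for all Lipschitz functions $\eta$ with compact support in the projection of $\Sg$. Multiplying by the functions $\var_k$ of (S2) and passing to the limit, we obtain the same identity for all $\eta\in C_0^\infty(\overline K)$. So $u$ is a Lipschitz weak solution of a quasilinear elliptic equation with a conormal boundary condition. The De Giorgi--Nash and Schauder theories imply that $u\in C^\infty(\overline K)$, see \cite{lu,lieberman}.

Finally, suppose that \eqref{eq:soft} holds and that $\theta:=100\,\ka\sqrt{b/d}<1$. This $\theta$ is adapted, by (ii). From $\sqrt\rho\geq\sqrt d\,s-\sqrt b$ and Lemma~\ref{lem:restore} we get $d\int_\Sg s^2d\sg\leq2\bar\rho+2b\leq42\,b$. On the set where $N\in\cone_1\setminus\cone_\theta$ we have $s^2>\theta^2/2$. Therefore
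\[
\sg(\{N\notin\cone_\theta\})\leq\frac{84\,b}{d\,\theta^2}<\frac{1}{110\,\ka^2}.
\]
A second application of Proposition~\ref{prop:dichotomy} gives $N\in\cone_\theta$, that is, $|\nabla u|\leq\theta$.
\end{proof}

\section{The mean normal of an isoperimetric region}
\label{sec:normal}

In this section we assume \eqref{eq:soft}. After a dilation we may suppose that $b=1$ and $a=1/\ka$.

\subsection{Reduction to the line}

Let
\[
w(t)=e^{-U(t)}:=\int_Ke^{-V(t,y)}\,dy,\qquad \mu_t:=\frac{e^{-V(t,y)}}{w(t)}\,dy,\qquad Z:=\ptl_tV-U'(t).
\]

\begin{lemma}
\label{lem:marginal}
We have $U\in C^{1,1}$ and $a\leq U''\leq1$. For all $t,r\in\rr$,
\begin{equation}
\label{eq:subg}
\int_Ke^{rZ}\,d\mu_t\leq e^{r^2/2}.
\end{equation}
Moreover, $|\int_BZ\,d\mu_t|\leq C_0\,\gi(\mu_t(B))$ for every Borel set $B\subseteq K$, where $C_0$ is universal.
\end{lemma}

\begin{proof}
The function $U-at^2/2$ is convex by Pr\'ekopa's theorem \cite{prekopa}. The function $t^2/2-U$ is convex because an integral of log-convex functions is log-convex. This proves the first claim. From $V(t-r,y)\leq V(t,y)-r\,\ptl_tV(t,y)+r^2/2$ and the convexity of $U$ we get
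\[
\int_Ke^{r\ptl_tV}d\mu_t\leq e^{r^2/2}\,\frac{w(t-r)}{w(t)}\leq e^{r^2/2+rU'(t)},
\]
which is \eqref{eq:subg}. In particular $Z$ has mean zero and variance at most one. So for the last claim we may assume that $x:=\mu_t(B)\leq1/2$. Jensen's inequality on $B$, optimized in $r$, gives $|\int_BZ\,d\mu_t|\leq x\sqrt{2\log(1/x)}$, and we conclude by \eqref{eq:gi}.
\end{proof}

We translate $t$ so that $U'(0)=0$. Then $w$ is bounded above and below by Gaussian functions depending only on $\ka$.

Let $E$ be an isoperimetric region of volume $v\leq1/2$, with perimeter $P$ and slices $E_t\subseteq K$. Put $g(t):=\mu_t(E_t)$, so that $\int gw\,dt=v$. Define $\tau_\pm$ by $\int_{-\infty}^{\tau_-}w=\int_{\tau_+}^{\infty}w=v$. Comparison with half-spaces gives
\begin{equation}
\label{eq:upper}
P\leq\min\{w(\tau_-),w(\tau_+)\}.
\end{equation}

\begin{lemma}
\label{lem:slices}
Let $\eps:=d^{-1/2}$. Then
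\begin{equation}
\label{eq:slices}
\int_\rr\gi(g)\,w\,dt\leq\eps P .
\end{equation}
For every Lipschitz function $\var:\rr\to[-1,1]$,
\begin{equation}
\label{eq:flux}
\bigg|\,P\int_\Sg\var h\,d\sg-\int_\rr(\var'-\var U')\,gw\,dt\,\bigg|\leq C_0\,\eps P .
\end{equation}
Consequently $g\in BV_{\mathrm{loc}}(\rr)$ and
\begin{equation}
\label{eq:bv}
\int_\rr w\,d|Dg|\leq(1+C_0\eps)P .
\end{equation}
\end{lemma}

\begin{proof}
By the slicing formula for sets of finite perimeter \cite[Sect.~18.3]{maggi}, we have $\int P_{\mu_t}(E_t)\,w\,dt=P\,\bar s\leq P$. Applying \eqref{eq:bl} to $\mu_t$ with $c=d$ gives \eqref{eq:slices}.

The field $\var(t)e$ is tangent to $\ptl\Om$, and $\ptl_tV\in L^1(\mu)$ by Lemma~\ref{lem:marginal}. The divergence theorem, with a cut-off at infinity, yields
\[
P\int_\Sg\var h\,d\sg=\int_E(\var'-\var\,\ptl_tV)\,d\mu=\int_\rr(\var'-\var U')\,gw\,dt-\int_\rr\var\,w\Big(\int_{E_t}Z\,d\mu_t\Big)dt .
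\]
Now \eqref{eq:flux} follows from Lemma~\ref{lem:marginal} and \eqref{eq:slices}. As $(\var'-\var U')w=(\var w)'$, taking the supremum over compactly supported $\var$ gives \eqref{eq:bv}.
\end{proof}

\subsection{An estimate uniform in the volume}

\begin{proposition}
\label{prop:mean}
For any $\ka\geq1$ and $\delta>0$ there is $C(\ka,\delta)$ with the following property. If \eqref{eq:soft} holds with $b/a=\ka$ and $d\geq C(\ka,\delta)\,b$, then every isoperimetric region satisfies $|\bar h|\geq1-\delta$.
\end{proposition}

\begin{proof}
Consider any sequence of dimensions, cylinders, densities and isoperimetric regions, with $b=1$, $a=1/\ka$ and $\eps=d^{-1/2}\to0$. It suffices to show that $|\bar h|\to1$ along a subsequence. We omit the index. Passing to complements and to a subsequence, we may assume that $v\leq1/2$ and $v\to v_\infty$.

\emph{Case 1: $v_\infty>0$.} Along a subsequence, $U\to U_\infty$ in $C^1_{\mathrm{loc}}$, where $a\leq U_\infty''\leq1$. Put $w_\infty=e^{-U_\infty}$. By \eqref{eq:upper} and \eqref{eq:bv} we may also assume that $g$ converges almost everywhere. By \eqref{eq:slices} the limit is the characteristic function of a set $B$, and $\int_Bw_\infty=v_\infty$.

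Let $J$ be the least $w_\infty$-perimeter of a half-line of measure $v_\infty$. Lower semicontinuity, \eqref{eq:bv} and \eqref{eq:upper} give
\[
P_{w_\infty}(B)\leq\liminf P\leq\limsup P\leq J .
\]
For a strictly log-concave density on $\rr$, half-lines are the only isoperimetric regions \cite[Cor.~4.8]{rcbm}. Hence $B$ is a half-line of perimeter $J$, and $P\to J$. Taking $\var=1$ in \eqref{eq:flux}, we obtain
\[
P\,\bar h\longrightarrow\int_Bw_\infty'\,dt=\pm J .
\]
Thus $|\bar h|\to1$.

\emph{Case 2: $v_\infty=0$.} Now $\tau_\pm\to\pm\infty$, so $\ell:=\min\{U'(\tau_+),-U'(\tau_-)\}\to\infty$. Since $U''\leq1$,
\[
v\geq w(\tau_\pm)\int_0^\infty e^{-|U'(\tau_\pm)|r-r^2/2}\,dr .
\]
Together with \eqref{eq:upper}, this gives
\begin{equation}
\label{eq:plv}
P\leq(1+o(1))\,\ell v .
\end{equation}
Also $U(t')-U(t)\geq\frac12(U'(t')^2-U'(t)^2)$ whenever $t$ lies between $0$ and $t'$, again because $U''\leq1$. In particular, $v\leq w(\tau_+)/\ell\leq e^{-\ell^2/2}$ eventually.

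Fix $\eta\in(0,1)$ and consider the interval $G:=\{|U'|\leq(1-\eta)\ell\}$. We claim that
\begin{equation}
\label{eq:core}
\int_Ggw\,dt=o(v).
\end{equation}
The previous inequality for $U$, with $t'=\tau_\pm$, and \eqref{eq:upper} show that $w\geq Pe^{\eta\ell^2/2}$ on $G$. By \eqref{eq:bv}, the essential oscillation of $g$ on $G$ is eventually at most $2e^{-\eta\ell^2/2}$. Since $\int_Gw\to1$, the essential infimum of $g$ on $G$ is eventually at most $2v$. Hence $g\leq4e^{-\eta\ell^2/2}$ on $G$. By \eqref{eq:gi} we get $\gi(g)\geq\frac12c_0\sqrt\eta\,\ell\,g$ on $G$, and \eqref{eq:core} follows from \eqref{eq:slices} and \eqref{eq:plv}.

Let $\var:=\max\{-1,\min\{1,U'/\ell\}\}$. Then $|\var'|\leq1/\ell$ and $\var U'\geq0$, and outside $G$ we have $\var U'\geq(1-\eta)^2\ell$. By \eqref{eq:core} and \eqref{eq:plv},
\[
\int_\rr(\var U'-\var')\,gw\,dt\geq\big((1-\eta)^2-o(1)\big)\,\ell v\geq\big((1-\eta)^2-o(1)\big)P .
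\]
So \eqref{eq:flux} gives $|\int_\Sg\var h\,d\sg|\geq(1-\eta)^2-o(1)$. On the other hand, $\Var_\sg\var\leq\ka/\ell^2\to0$ by \eqref{eq:poincare}. Since $|\bar\var|\leq1$, we conclude that
\[
|\bar h|\geq|\bar\var\,\bar h|\geq\Big|\int_\Sg\var h\,d\sg\Big|-\sqrt{\Var_\sg\var}\geq(1-\eta)^2-o(1).
\]
As $\eta$ is arbitrary, $|\bar h|\to1$.
\end{proof}

\section{Characterization of isoperimetric regions}
\label{sec:main}

\subsection{Regularity and the graph property}

\begin{theorem}[Minimizers are smooth graphs]
\label{th:main}
For every $\ka\geq1$ there is $C(\ka)$ with the following property. Let $n\geq1$, let $K\subseteq\rr^n$ be a smooth convex open set, and let $e^{-V}$ be a probability density on $\Om=\rr\times K$, with $V\in C^\infty(\overline\Om)$. Suppose that \eqref{eq:soft} holds with $b/a=\ka$ and $d\geq C(\ka)\,b$. Then every isoperimetric region, of any volume, equals $\{t<u(y)\}$ or $\{t>u(y)\}$ for some $u\in C^\infty(\overline K)$ with
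\[
|\nabla u|\leq\min\big\{1,\,100\,\ka\sqrt{b/d}\,\big\}.
\]
\end{theorem}

\begin{proof}
Take $C(\ka):=\max\{1,C(\ka,\delta)\}$ with $\delta=1/(400\ka^2)$, as given by Proposition~\ref{prop:mean}. Isoperimetric regions are stable, and $d\geq b$. So Theorem~\ref{th:flat} applies.
\end{proof}

\begin{remark}
The order of the slope is optimal. Let $V=(t^2+\sqrt d\,ty+dy^2)/2$ on $\rr^2$, up to an additive constant, with $d$ large. Here $b=1$ and $a\to3/4$ as $d\to\infty$. By \eqref{eq:bl}, the half-planes normal to the first eigenvector of $\hs$ are minimizers. Their slope is asymptotic to $1/(2\sqrt d)$.
\end{remark}

\subsection{Uniqueness}

\begin{theorem}
\label{th:unique}
For any $\ka\geq1$ and $v\in(0,1)$ there is $C_1(\ka,v)$ with the following property. Assume the hypotheses of Theorem~\ref{th:main}, and suppose also that $\hs\leq\ka d\,\Id$ and $d\geq C_1(\ka,v)\,b$. Then at most one isoperimetric region of volume $v$ has the form $\{t<u\}$, and at most one has the form $\{t>u\}$. In particular, for $v=1/2$ the minimizer is unique up to complement.
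\end{theorem}

\begin{proof}
We normalize as in Section~\ref{sec:normal}. The letter $C$ denotes constants depending only on $\ka$ and $v$, and $o(1)$ denotes quantities that tend to zero as $d\to\infty$, at a rate depending only on $\ka$ and $v$.

By symmetry it suffices to consider two minimizers $\{t<u_0\}$ and $\{t<u_1\}$ of volume $v$. Put $\delta:=u_1-u_0$ and $u_r:=u_0+r\delta$ for $r\in[0,1]$. These functions $u_r$ are $\theta$-Lipschitz with $\theta=o(1)$. We write $w_r(y):=e^{-V(u_r(y),y)}$. In integrals against $w_r$, the derivatives $V_t$ and $V_{tt}$ are evaluated on the graph of $u_r$. Define
\[
X(r):=\int_K\big(|\nabla\delta|^2+\delta^2V_t^2\big)\,w_r\,dy,\qquad M(r):=\int_K\delta\,w_r\,dy .
\]
Since $a\,\Id\leq\hs\leq\ka d\,\Id$, all integrals below converge and can be differentiated under the integral sign.

\emph{Step 1: the graphs concentrate near a cross-section.} Define $t_0$ by $\int_{-\infty}^{t_0}w=v$, and put $m:=\mu_{t_0}$. The numbers $|t_0|$, $|U'(t_0)|$ and $w(t_0)^{\pm1}$ are at most $C$. For $i=0,1$ we have $\Var_\mu u_i\leq\ka\theta^2$ by \eqref{eq:lsi}. As $\mu(\{t<u_i\})=v$ and $w$ is bounded, this forces $\int u_i\,d\mu=t_0+o(1)$. Moreover,
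\[
\Big|\frac{d}{dt}\int_Ku_i\,d\mu_t\Big|=\Big|\int_Ku_iZ\,d\mu_t\Big|\leq\frac{\theta}{\sqrt d},
\]
so that $\int u_i\,dm=t_0+o(1)$ as well. Put $\xi:=u_r-t_0$. Gaussian concentration for $m$ provides $\gamma=o(1)$ such that
\begin{equation}
\label{eq:xi}
\int_Ke^{\xi^2/\gamma}\,dm\leq2,\qquad r\in[0,1].
\end{equation}

Let $\zeta(y):=V(u_r(y),y)-V(t_0,y)$, so that $w_r\,dy=w(t_0)\,e^{-\zeta}\,dm$. With $Z$ evaluated at $t_0$, we have
\[
|\zeta|\leq|\xi|\,(C+|Z|+|\xi|),\qquad |V_t(u_r(y),y)|\leq C+|Z|+|\xi| .
\]
From \eqref{eq:subg} and \eqref{eq:xi} we get $\int e^{2|\zeta|}dm=1+o(1)$, and then
\begin{equation}
\label{eq:moments}
\frac1C\leq\int_Kw_r\,dy\leq C,\qquad\int_K|V_t|\,w_r\,dy\leq C,\qquad\int_K\delta^2w_r\,dy=o(1).
\end{equation}

\emph{Step 2: a Poincar\'e inequality.} Let $F:=\delta\,e^{-\zeta/2}$, so that $\int\delta^2w_r\,dy=w(t_0)\int F^2dm$. The bounds on $\hs$ imply that $|\nabla_yV_t|\leq\sqrt{\ka d}$. Hence $|\nabla\zeta|\leq\theta|V_t|+\sqrt{\ka d}\,|\xi|$, and
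\[
\frac1d\int|\nabla F|^2dm\leq\frac Cd\,X(r)+C\int F^2\xi^2\,dm .
\]
The entropy inequality, \eqref{eq:xi} and \eqref{eq:lsi} give
\[
\int F^2\xi^2\,dm\leq\gamma\Big(\Ent_m(F^2)+\int F^2dm\Big)\leq\gamma\Big(\frac2d\int|\nabla F|^2dm+\int F^2dm\Big).
\]
Therefore $\Var_mF\leq d^{-1}\int|\nabla F|^2dm\leq o(1)\big(X(r)+\int F^2dm\big)$. On the other hand,
\[
\int F\,dm=\frac{M(r)}{w(t_0)}+\int F\,(1-e^{-\zeta/2})\,dm,
\]
and $\|1-e^{-\zeta/2}\|_{L^2(m)}=o(1)$. We conclude that $\int\delta^2w_r\,dy\leq o(1)X(r)+CM(r)^2$.

Let $\mathcal V(r):=\mu(\{t<u_r\})$. Then $\mathcal V'=M$ and $\mathcal V(0)=\mathcal V(1)$, so $M$ vanishes somewhere in $[0,1]$. Since $M'=-\int\delta^2V_t\,w_r\,dy$, the Cauchy--Schwarz inequality and \eqref{eq:moments} give $M(r)^2\leq o(1)\int_0^1X$. Thus
\begin{equation}
\label{eq:poinc2}
\int_K\delta^2w_r\,dy\leq o(1)\Big(X(r)+\int_0^1X\Big).
\end{equation}

\emph{Step 3: convexity.} Put $S:=\sqrt{1+|\nabla u_r|^2}$ and $\mathcal P(r):=\int_KS\,w_r\,dy$. For $i=0,1$, the minimality of $u_i$ gives $\mathcal P'(i)=\la_i\mathcal V'(i)$. The multiplier is determined by the translations along $e$:
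\[
\la_i=-\frac{\int S\,V_t\,w_i\,dy}{\int w_i\,dy},\qquad |\la_i|\leq C .
\]
Let $\mathcal G_i:=\mathcal P-\la_i\mathcal V$. Then
\[
\mathcal G_i''=\int_K\bigg\{\frac{|\nabla\delta|^2}{S}-\frac{\escpr{\nabla u_r,\nabla\delta}^2}{S^3}-\frac{2\delta V_t\escpr{\nabla u_r,\nabla\delta}}{S}+\delta^2\big(SV_t^2-SV_{tt}+\la_iV_t\big)\bigg\}w_r\,dy .
\]
As $\theta=o(1)$ and $V_{tt}\leq1$, we obtain from \eqref{eq:poinc2}
\[
\mathcal G_i''(r)\geq\frac12X(r)-C\int_K\delta^2w_r\,dy\geq\frac14X(r)-o(1)\int_0^1X .
\]
Now $\mathcal G_i(0)=\mathcal G_i(1)$ and $\mathcal G_i'(i)=0$. Taylor's formula gives
\[
0=\int_0^1\big\{(1-r)\,\mathcal G_0''(r)+r\,\mathcal G_1''(r)\big\}\,dr\geq\Big(\frac14-o(1)\Big)\int_0^1X .
\]
For large $d$ this implies $X\equiv0$, and then $\delta=0$ by \eqref{eq:poinc2}.
\end{proof}

\begin{corollary}[Elongated measures]
\label{cor:stretch}
For every $\ka\geq1$ there is $L(\ka)$ with the following property. Let $V_0\in C^\infty(\rrn)$ satisfy $a_0\,\Id\leq\nabla^2V_0\leq\ka a_0\,\Id$ for some $a_0>0$, and let $L\geq L(\ka)$. For the density proportional to $e^{-V_0(t/L,y)}$, every isoperimetric boundary is a smooth entire graph of slope at most $100\,\ka^{3/2}/L$. Exactly one isoperimetric boundary bisects the measure.
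\end{corollary}

\begin{proof}
For $L\geq1$, condition \eqref{eq:soft} holds with $a=a_0/L^2$, $b=\ka a_0/L^2$ and $d=a_0$. Also $\hs\leq\ka d\,\Id$. Apply Theorems~\ref{th:main} and \ref{th:unique}, the latter with $v=1/2$.
\end{proof}

\subsection{Log-concave perturbations of Gaussian measures}

\begin{theorem}
\label{th:gauss}
Let $d>1$, and let $V=(t^2+d|y|^2)/2+W$ on $\Om=\rr\times K$, where $W\in C^\infty(\overline\Om)$ is convex and $e^{-V}$ is a probability density. Suppose that
\[
|\nabla\ptl_tW|\leq\eps:=\frac{1-1/d}{1500}.
\]
Then every isoperimetric region, of any volume, is bounded by the graph $t=u(y)$ of a function $u\in C^\infty(\overline K)$ with $|\nabla u|\leq1$.
\end{theorem}

\begin{proof}
Here \eqref{eq:soft} holds with $a=1$ and $b=1+\eps\leq d$. Let $E$ be a minimizer of volume $v$.

First we show that $P(E)\leq\sqrt b\ \gi(v)$. Let $w=e^{-U}$ be the marginal density of $t$, and let $\tau$ satisfy $\int_{-\infty}^\tau w=v$. As in Lemma~\ref{lem:marginal} we have $U''\leq b$. So $w$ lies above a Gaussian function of variance $1/b$ that touches it at $\tau$. Let $x_1\leq v$ and $x_2\leq1-v$ be the masses of this function on the two sides of $\tau$. Then
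\[
P(E)\leq w(\tau)=\sqrt b\,(x_1+x_2)\,\gi\Big(\frac{x_1}{x_1+x_2}\Big)\leq\sqrt b\ \gi(v).
\]
The last inequality holds because a nonnegative concave function on the positive quadrant is nondecreasing in each variable.

Next we apply \eqref{eq:bl} in the coordinates $(t,\sqrt d\,y)$, in which $\hs\geq\Id$. This gives
\[
\int_\Sg\sqrt{h^2+s^2/d}\ d\sg\geq\frac{\gi(v)}{P(E)}\geq\frac{1}{\sqrt{1+\eps}}.
\]
By Jensen's inequality $(1-1/d)\int_\Sg s^2d\sg\leq\eps$, that is, $\int_\Sg s^2d\sg\leq1/1500$.

Let $h_\pm$ be the positive and negative parts of $h$. They satisfy $\ind(h_+,h_-)=0$. If both $\ind(h_+,h_+)$ and $\ind(h_-,h_-)$ were negative, a combination of $h_+$ and $h_-$ with mean zero would contradict Proposition~\ref{prop:stab}. Passing to the complement, we may thus assume that $\ind(h_-,h_-)\geq0$. By Lemma~\ref{lem:jacobi},
\[
0\leq\ind(h_-,h_-)=\int_\Sg h_-\,\hs(N,e)\,d\sg\leq\int_\Sg\big(\eps\,h_--h_-^2\big)\,d\sg .
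\]
Hence $\int_\Sg h_-\,d\sg\leq\eps$, and
\[
\bar h\geq\int_\Sg h^2\,d\sg-2\eps\geq1-\frac{1}{500}\geq1-\frac{1}{400\,(1+\eps)^2}.
\]
The result follows from Theorem~\ref{th:flat}.
\end{proof}

\subsection{Spirals}

We finish by showing that the graph property may fail when no direction is distinguished.

\begin{proposition}
\label{prop:spiral}
For every $\eps\in(0,1/2]$ there is an even function $V\in C^\infty(\rr^2)$ with $\|\hs-\Id\|\leq\eps$ and the following property. For any $c>0$, every proper half-infinite curve of constant weighted mean curvature for the density $e^{-cV}$ winds infinitely many times around the origin. In particular, no isoperimetric region is bounded by a graph over a line.
\end{proposition}

\begin{proof}
Use polar coordinates $(r,\vartheta)$. Let $\chi$ be a smooth function that vanishes near $0$ and equals $1$ on $[1,\infty)$. For small $\eta>0$ put
\[
V:=\frac{r^2}{2}\big(1+\eta\,\chi(r)\cos2\phi\big),\qquad\phi:=\vartheta-\frac\eta2\log r .
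\]
Then $V$ is smooth and even, and $\|\hs-\Id\|\leq C\eta\leq\eps$. For $r\geq1$, the gradient lines of $V$ satisfy
\[
\frac{d\vartheta}{d\log r}=F(\phi):=\frac{-\eta\sin2\phi}{1+\eta\cos2\phi+\frac12\eta^2\sin2\phi}.
\]

Let $\Gamma:[0,\infty)\to\rr^2$ be a unit speed curve with $|\Gamma|\to\infty$ and constant weighted mean curvature. Let $\omega$ be the angle from $\nabla V(\Gamma)$ to $\Gamma'$. The curvature of $\Gamma$ equals $c\,|\nabla V|\sin\omega$ plus a constant. The direction of $\nabla V(\Gamma)$ turns at speed $O(1/|\Gamma|)$. Hence
\[
\omega'=c\,|\nabla V|\sin\omega+O(1).
\]
Fix $\omega_0\in(0,\pi/2)$, and suppose that $\omega\in[\omega_0,2\pi-\omega_0]$ modulo $2\pi$ at some sufficiently late time. Since $|\nabla V|\to\infty$ along $\Gamma$, the angle $\omega$ then enters $[2\pi/3,4\pi/3]$ and stays there. Consequently $V\circ\Gamma$ eventually decreases, which contradicts $|\Gamma|\to\infty$. Thus $\omega\to0$ modulo $2\pi$.

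It follows that $r$ eventually increases along $\Gamma$, and that
\[
\frac{d\phi}{d\log r}=F(\phi)-\frac\eta2+o(1).
\]
For large $r$, the right-hand side is negative when $\phi\in\pi/4+\pi\mathbb Z$ and positive when $\phi\in-\pi/4+\pi\mathbb Z$. So $\phi$ remains bounded, and $\vartheta=\frac\eta2\log r+O(1)\to\infty$.

Isoperimetric boundaries in the plane are smooth and have constant weighted mean curvature. A graph over a line has proper ends, and it meets the orthogonal line through the origin only once. Hence it cannot be an isoperimetric boundary.
\end{proof}

\begin{remark}
Take $c=1+4\eps$ and $d=1+\eps$. Then $W:=cV-(t^2+dy^2)/2$ is convex, and $\|\nabla^2W\|\leq7(d-1)$. So the bound on $|\nabla\ptl_tW|$ in Theorem~\ref{th:gauss} is optimal, up to a universal factor, as $d\to1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ab}
R.~Atar and K.~Burdzy, \emph{On Neumann eigenfunctions in lip domains}, J. Amer. Math. Soc. \textbf{17} (2004), 243--265.

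\bibitem{be}
D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de probabilit\'es XIX, Lecture Notes in Math., vol. 1123, Springer, 1985, pp.~177--206.

\bibitem{bl}
D.~Bakry and M.~Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite-dimensional diffusion generator}, Invent. Math. \textbf{123} (1996), 259--281.

\bibitem{bbj}
M.~Barchiesi, A.~Brancolini, and V.~Julin, \emph{Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality}, Ann. Probab. \textbf{45} (2017), 668--697.

\bibitem{bdg}
E.~Bombieri, E.~De~Giorgi, and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem{borell}
C.~Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. \textbf{30} (1975), 207--216.

\bibitem{bcm}
F.~Brock, F.~Chiacchio, and A.~Mercaldo, \emph{A class of degenerate elliptic equations and a Dido's problem with respect to a measure}, J. Math. Anal. Appl. \textbf{348} (2008), 356--365.

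\bibitem{caffarelli}
L.~A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

\bibitem{castro}
K.~Castro, \emph{Isoperimetric inequalities in cylinders with density}, Nonlinear Anal. \textbf{217} (2022), 112726.

\bibitem{jerison}
D.~Jerison, \emph{The two hyperplane conjecture}, Acta Math. Sin. (Engl. Ser.) \textbf{35} (2019), 728--748; arXiv:1809.10759.

\bibitem{kz}
A.~V. Kolesnikov and R.~I. Zhdanov, \emph{On isoperimetric sets of radially symmetric measures}, arXiv:1002.1829.

\bibitem{lu}
O.~A. Ladyzhenskaya and N.~N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{lieberman}
G.~M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{12} (1988), 1203--1219.

\bibitem{maggi}
F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

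\bibitem{mr}
M.~McGonagle and J.~Ross, \emph{The hyperplane is the only stable, smooth solution to the isoperimetric problem in Gaussian space}, Geom. Dedicata \textbf{178} (2015), 277--296.

\bibitem{morgan}
F.~Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.

\bibitem{prekopa}
A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem{rv}
M.~Ritor\'e and E.~Vernadakis, \emph{Isoperimetric inequalities in convex cylinders and cylindrically bounded convex bodies}, arXiv:1401.3542.

\bibitem{rosales}
C.~Rosales, \emph{Isoperimetric and stable sets for log-concave perturbations of Gaussian measures}, Anal. Geom. Metr. Spaces \textbf{2} (2014), 328--358; arXiv:1403.4510.

\bibitem{rosales2}
C.~Rosales, \emph{Stable and isoperimetric regions in some weighted manifolds with boundary}, Nonlinear Anal. \textbf{205} (2021), 112217.

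\bibitem{rcbm}
C.~Rosales, A.~Ca\~nete, V.~Bayle, and F.~Morgan, \emph{On the isoperimetric problem in Euclidean space with density}, Calc. Var. Partial Differential Equations \textbf{31} (2008), 27--46.

\bibitem{sz2}
P.~Sternberg and K.~Zumbrun, \emph{A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces}, J. Reine Angew. Math. \textbf{503} (1998), 63--85.

\bibitem{sz}
P.~Sternberg and K.~Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. \textbf{7} (1999), 199--220.

\bibitem{st}
V.~N. Sudakov and B.~S. Tsirel'son, \emph{Extremal properties of half-spaces for spherically invariant measures}, Zap. Nauchn. Sem. LOMI \textbf{41} (1974), 14--24.

\bibitem{weinberger}
H.~F. Weinberger, \emph{Invariant sets for weakly coupled parabolic and elliptic systems}, Rend. Mat. (6) \textbf{8} (1975), 295--310.

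\end{thebibliography}

\end{document}
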